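# The Tutte polynomial off the real plane: hardness of approximation, and density of zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Tutte polynomial $t(M;x,y)$ at pairs of complex numbers that are not both real. A two-terminal graph, substituted for an edge, behaves like an edge carrying a certain weight. We prove that these weights are dense in the Riemann sphere at every such pair, apart from explicit exceptions.

The first consequence is a complete dichotomy for regular matroids. At each algebraic point outside the real plane, either the Tutte polynomial can be evaluated exactly in polynomial time, or it is #P-hard to approximate its modulus within any constant factor. Graphs suffice for the hardness, except possibly when $y=1$ and $|x|\le 1$.

The second consequence is that the zeros of Tutte polynomials of graphs are dense on every complex curve other than $(x-1)(y-1)=1$ and, possibly, $y=1$. In particular, the roots of all-terminal reliability polynomials are dense in the whole complex plane, which answers negatively the question of whether they are bounded.

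## 1. Introduction

The Tutte polynomial of a matroid enumerates its bases by internal and external activity. Gioan and Las Vergnas [11] refined this enumeration by writing each coefficient as a sum of products of beta invariants of minors. All these terms are non-negative, so nothing cancels when $x,y\ge 0$. This paper is about what happens when $x$ or $y$ is not real. Can the size of $t(M;x,y)$ still be estimated, and where can it vanish?

Exact evaluation was classified by Jaeger, Vertigan and Welsh [14]. Put $q=(x-1)(y-1)$ and $j=e^{2i\pi/3}$. Outside the real plane, exact evaluation is #P-hard except when $q=1$ and at the four *special points*
$$(i,-i),\qquad(-i,i),\qquad(j,j^2),\qquad(j^2,j).$$
The value at $(j,j^2)$ was determined for ternary matroids by Gioan and Las Vergnas [10].

Our main result (Theorem 3.6) is that allowing approximation changes nothing. **At every other non-real algebraic point, approximating $|t(M;x,y)|$ within a constant factor is #P-hard for regular matroids.** To our knowledge, such hardness was previously known in the following cases.

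- Kuperberg [16] treated the Jones polynomial of links and some planar Tutte evaluations. Goldberg and Guo [12] treated various complex Ising and Tutte parameters.
- Galanis, Goldberg and Herrera-Poyatos [9] treated the non-real points with $q$ real and $q\ge2$.
- Bencs, Huizing and Regts [1] treated the chromatic line $y=0$, together with a range of points accessible by series–parallel networks.
- Bencs, Piombi and Regts [2] treated the part $|y|>1$ of the reliability line $x=1$.

Our second result (Theorem 5.2) states that isolated zeros of Tutte polynomials of graphs are dense on every complex curve, with at most two exceptions. Three lines deserve mention.

- On $y=0$ we retrieve Sokal's theorem [19] that chromatic roots are dense in $\mathbb C$.
- On $x=0$ we obtain that flow roots are dense in $\mathbb C$. The duals of Sokal's planar examples leave out the disc $|q-1|<1$, see [8].
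- On $x=1$ we obtain that reliability roots are dense in $\mathbb C$. Brown and Colbourn [4] conjectured that these roots lie in the closed unit disc. Royle and Sokal [18] disproved this with roots of modulus about $1.04$. Brown and Mol [5] reached about $1.11$, and left open whether any constant bound exists. None does, even for simple graphs.

Both results come from one structural statement, the density of the weights of networks (Theorem 4.3). Series and parallel compositions do not always produce it. Our additional step is to join an apex to a network by edges of nearly zero label. This lowers $q$ by one inside the network, and at the lowered value series and parallel compositions are effective again.

Several ingredients are borrowed. Sokal [19] used theta graphs to produce zeros, and joins with cliques to translate chromatic roots. Locating the root of an affine function with an approximation oracle is due to Goldberg and Jerrum [13], and was adapted to complex parameters in [1, 3, 12]. Reaching exponential precision with finitely many contracting maps is due to Bezáková, Galanis, Goldberg and Štefankovič [3].

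Let us be precise about the limits of the paper. We do not classify real points. On the disc $y=1$, $|x|\le1$, we obtain hardness and density of zeros for cographic matroids, but not for graphic ones.

## 2. Preliminaries

*Generalities.*

Graphs are finite and connected, and may have loops and parallel edges. For a graph $G=(V,E)$ and $A\subseteq E$, let $k(A)$ be the number of components of $(V,A)$, and let $\nu(A)=|A|-|V|+k(A)$. Then
$$t(G;x,y)=\sum_{A\subseteq E}(x-1)^{k(A)-1}(y-1)^{\nu(A)}.$$
For the dual matroid we have $t(M^*;x,y)=t(M;y,x)$. We write $t(G)$ when the point is fixed. A point is *non-real* if it is not in $\mathbb R^2$.

*External activities and reliability.*

The polynomial $t(G;1,y)$ enumerates spanning trees by external activity. If edges fail independently with probability $p$, then $G$ stays connected with probability
$$(1-p)^{|V|-1}\,p^{|E|-|V|+1}\;t(G;1,1/p).$$
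The roots of this polynomial in $p$ are the *reliability roots* of $G$. Large reliability roots are thus zeros of $t(G;1,y)$ close to the origin.

*Results on computation.*

Hardness refers to polynomial-time Turing reductions. Regular matroids are given by totally unimodular matrices. We use three known facts.

- **(C1)** At a non-real algebraic point which has $q\ne1$ and is not special, exact evaluation of $t(G;x,y)$ for graphs is #P-hard [14].
- **(C2)** At an algebraic point with $q=1$, and at the special points, $t(M;x,y)$ can be evaluated exactly in polynomial time for regular matroids [10, 14, 17, 20].
- **(C3)** An element of a fixed number field $\mathbb K\subset\mathbb C$, whose minimal polynomial over $\mathbb Z$ has coefficients of at most $h$ bits, can be recovered exactly in time polynomial in $h$ from polynomially many of its binary digits. This follows from [15] and polynomial factorization over $\mathbb K$.

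*Directions of powers.*

We use the following elementary fact twice.

- **(D)** Let $\xi\notin\mathbb R$ and $c\neq0$. The limit points of the directions of $c\,\xi^{-k}$, as $k\to\infty$, do not all lie in a closed half-plane bounded by a line through $0$.

Indeed, they form a coset of a closed subgroup of the unit circle having at least three elements.

## 3. Networks and their weights, and complexity of approximation at non-real points

In this section we define the weights of networks and state the main theorem. Its proof is given at the end of the paper, once the structure of the set of weights is known. The substitution formulas below are classical, see [6, 7].

**Definition 3.1.** A *network* is a graph $H$ with two distinct vertices called *terminals*. Call $A\subseteq E(H)$ *joining* if it connects the terminals. Put
$$a_H=\sum_{A\text{ not joining}}(x-1)^{k(A)-2}(y-1)^{\nu(A)},\qquad b_H=\sum_{A\text{ joining}}(x-1)^{k(A)-1}(y-1)^{\nu(A)}.$$
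If $(a_H,b_H)\ne(0,0)$, the *weight* of $H$ is $w_H=b_H/a_H$, a point of the Riemann sphere $\mathbb P$. A single edge has weight $1$.

**Lemma 3.2.** *Let $H,H'$ be networks with pairs $(a,b)$, $(a',b')$.*

1. *We have $t(H)=(x-1)a+b$. The graph $\overline H$ obtained by identifying the terminals has $t(\overline H)=a+(y-1)b$.*
2. *Let $e$ be an edge of $G$ that is neither a loop nor a bridge. The graph $G[H]$ obtained by replacing $e$ with $H$ has $t(G[H])=a\,t(G\backslash e)+b\,t(G/e)$.*
3. *The parallel composition of $H$ and $H'$ has the pair $\bigl(aa',\ ab'+a'b+(y-1)bb'\bigr)$.*
4. *Their series composition has the pair $\bigl(ab'+a'b+(x-1)aa',\ bb'\bigr)$.*

*Proof.* In each defining sum, sort the edge sets according to whether their traces on $H$ and $H'$ are joining. For instance, consider 2, and an edge set $A_0\cup A$ with $A_0\subseteq E(G)\setminus e$ and $A\subseteq E(H)$. If $A$ is not joining, this set has $k(A_0)+k(A)-2$ components and nullity $\nu(A_0)+\nu(A)$, with $A_0$ read in $G\backslash e$. If $A$ is joining, it has $k(A_0)+k(A)-1$ components and nullity $\nu(A_0)+\nu(A)$, with $A_0$ read in $G/e$. The other items are obtained in the same way. ∎

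**Definition 3.3.** For a fixed point $(x,y)$, let $W\subseteq\mathbb P$ be the closure of the set of weights of networks. Put
$$X(w)=1+\frac{x-1}{w},\qquad Y(w)=1+(y-1)w,$$
$$\mathcal X=\{X(w): w\in W,\ w\neq0\},\qquad \mathcal Y=\{Y(w): w\in W,\ w\ne\infty\}.$$

**Observation 3.4.** The following properties come from Lemma 3.2 and continuity.

- Parallel composition acts on finite weights by $w\oplus w'=w+w'+(y-1)ww'$, and it multiplies the values of $Y$. Series composition acts likewise on the inverses of non-zero weights, with $x$ in place of $y$, and it multiplies the values of $X$. The set $W$ is stable under both operations.
- The sets $\mathcal X$ and $\mathcal Y$ are closed in $\mathbb C$ and stable under multiplication. They contain $x$ and $y$ respectively.
- If $q\ne0$, the involution $f(z)=1+q/(z-1)$ exchanges $\mathcal X\setminus\{1\}$ and $\mathcal Y\setminus\{1\}$.

These properties are symmetric under the exchange of $x$ with $y$, of $w$ with $1/w$, and of series with parallel.

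**Definition 3.5.** A point $(x,y)$ is *ordinary* if it is non-real, is not special, has $q\ne1$, and does not satisfy both $y=1$ and $|x|\le1$.

To *approximate $|t|$ within a factor $K$* means to output a rational number between $|t|/K$ and $K|t|$.

**Theorem 3.6.** *Let $(x,y)$ be a non-real pair of algebraic numbers, and let $K>1$. If $q=1$ or $(x,y)$ is special, then $t(M;x,y)$ can be computed exactly in polynomial time for regular matroids $M$.*

*Otherwise, approximating $|t(M;x,y)|$ within a factor $K$ is #P-hard for regular matroids. It is already #P-hard for graphs if $(x,y)$ is ordinary, and for cographic matroids if $y=1$.*

## 4. Density of weights (and the underlying shift of $q$ by a cone)

We begin with a sufficient condition for density. Then we introduce colouring sums, in which $q$ is an independent variable, and we show that the condition holds at every ordinary point.

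**Lemma 4.1.** *If $\mathcal X$ or $\mathcal Y$ contains a non-real number of modulus greater than $1$, then $W=\mathbb P$.*

*Proof.* By symmetry, assume that $\xi\in\mathcal X$ is such a number. Then $x\neq1$, and $w_k=(x-1)/(\xi^k-1)$ belongs to $W$ for all $k\geq1$.

Define $\psi(u)=(e^{(y-1)u}-1)/(y-1)$ if $y\ne1$, and $\psi(u)=u$ if $y=1$. Then $\psi(u+u')=\psi(u)\oplus\psi(u')$. Hence $S=\psi^{-1}(W)$ is a closed subset of $\mathbb C$ that is stable under addition.

Since $\psi(0)=0$ and $\psi'(0)=1$, the set $S$ contains numbers $u_k=(x-1)\xi^{-k}(1+o(1))$. These tend to $0$, so their positive integer multiples accumulate on the whole ray through each of their limit directions. These rays lie in $S$. By (D), they generate $\mathbb C$ as a convex cone, and so $S=\mathbb C$.

The image of $\psi$ omits at most two points of $\mathbb P$. Therefore $W=\mathbb P$. ∎

Now give each edge $e$ a complex *label* $Y_e$, and put $v(A)=\prod_{e\in A}(Y_e-1)$. For a labelled graph $G$ and a labelled network $H$, define the following polynomials in $q$:
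$$Z_q(G)=\sum_Aq^{k(A)}v(A),$$
$$Z^{\ne}_q(H)=\sum_{A\text{ not joining}}q^{k(A)-2}v(A),\qquad Z^{=}_q(H)=Z_q^{\ne}(H)+\sum_{A\text{ joining}}q^{k(A)-1}v(A).$$

For an integer $q\ge2$, these are sums over the $q$-colourings of the vertices, each colouring contributing the product of the labels of its monochromatic edges. In $Z^{\ne}_q$ the terminals have two prescribed distinct colours, and in $Z_q^=$ they have one prescribed common colour. When $Z_q^{\neq}(H)\ne0$, put $R_q(H)=Z^=_q(H)/Z^{\ne}_q(H)$.

If all labels equal $y$ and $q=(x-1)(y-1)$, comparing terms gives
$$q^{-1}Z_q(G)=(y-1)^{|V|-1}t(G),\tag{1}$$
$$Z^{\ne}_q(H)=(y-1)^{|V|-2}a_H,\qquad Z_q^=(H)=(y-1)^{|V|-2}\bigl(a_H+(y-1)b_H\bigr).\tag{2}$$
Here $q^{-1}Z_q$ is a polynomial in $q$, so (1) makes sense at $q=0$.

**Lemma 4.2.** *The colouring sums have the following properties.*

1. *We have $Z_q(H)=qZ_q^=(H)+q(q-1)Z_q^{\ne}(H)$. Both $Z_q^=$ and $Z_q^{\neq}$ are multiplicative under parallel composition.*
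2. *Replacing an edge $e$ by a labelled network $N$ with $Z_q^{\neq}(N)\neq0$ amounts to giving $e$ the label $R_q(N)$ and multiplying each sum by $Z^{\ne}_q(N)$.*
3. *Let $H$ be a path whose ends are the terminals, with all labels different from $1$, and let $q\ne0$. Put $\xi=\prod_e\bigl(1+q/(Y_e-1)\bigr)$. If $\xi\ne1$, then $Z_q^{\ne}(H)\ne0$ and $R_q(H)=1+q/(\xi-1)$.*
4. *Let the* cone *$\widehat H$ be obtained by joining a new vertex to all vertices of $H$, terminals included, by edges labelled $0$. Then*
$$Z_q(\widehat H)=q\,Z_{q-1}(H),\qquad Z^=_q(\widehat H)=(q-1)Z^=_{q-1}(H),\qquad Z^{\ne}_q(\widehat H)=(q-2)Z^{\ne}_{q-1}(H).$$
5. *Let $y\ne1$ and $q=(x-1)(y-1)$. If all labels of $H$ lie in $\mathcal Y$ and $Z^{\ne}_q(H)\neq0$, then $R_q(H)\in\mathcal Y$.*

*Proof.* After clearing denominators, items 1, 2 and 4 are polynomial identities, so it suffices to check them for large integers $q$. Items 1 and 2 are then immediate from the description by colourings. For item 4, first choose the colour of the new vertex, and observe that no other vertex may use it.

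For item 3, the only joining set is $E$. Hence $Z_q^=-Z_q^{\ne}=v(E)$ and
$$qZ_q^{\ne}=\prod_e(q+Y_e-1)-v(E)=v(E)(\xi-1).$$

For item 5, formula (2) shows that a network $N$ with $a_N\ne0$, labelled by $y$ throughout, has $R_q(N)=Y(w_N)$. Every element of $\mathcal Y$ is a limit of such values. Substitute such networks for the edges of $H$, apply item 2, and pass to the limit. ∎

**Theorem 4.3.** *At every ordinary point, the weights of networks are dense in $\mathbb P$.*

*Proof.* Let $(x,y)$ be ordinary, and assume that $W\ne\mathbb P$. By Lemma 4.1, every element of $\mathcal X\cup\mathcal Y$ of modulus greater than $1$ is real. If $y=1$, then $x$ is non-real and $|x|>1$, which is a contradiction. So $y\ne1$.

*First, we prove that $\mathcal X$ and $\mathcal Y$ lie in the closed unit disc.*

Suppose that $q$ is real. Then $y$ is non-real, since otherwise $x=1+q/(y-1)$ would be real too. If $\eta\in\mathcal Y$ had $|\eta|>1$, then $\eta$ would be real, and $\eta^ky\in\mathcal Y$ would be non-real of large modulus. The same argument applies to $\mathcal X$ when $q\neq0$, because $x$ is then non-real. When $q=0$, we have $x=1$ and $\mathcal X=\{1\}$.

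Suppose that $q$ is non-real, and that $\eta\in\mathcal Y$ has $|\eta|>1$. After squaring, $\eta$ is a real number greater than $1$. The numbers $f(\eta^k)=1+q/(\eta^k-1)$ belong to $\mathcal X$ and are non-real, so they have modulus at most $1$. This forces $\operatorname{Re}q<0$, and then $|f(\eta^k)|<1$ for large $k$. Taking powers gives $0\in\mathcal X$, and hence $f(0)=1-q\in\mathcal Y$. But $1-q$ is non-real with real part greater than $1$, a contradiction. The case of $\mathcal X$ is symmetric.

*Second, we prove that $0\in\mathcal Y$.*

Otherwise $\mathcal Y$ has no element of modulus less than $1$. It is then a closed subsemigroup of the unit circle, hence a group.

If $q=0$, then $x=1$, and a path with two edges has weight $1/2$. So $(1+y)/2\in\mathcal Y$, and this number has modulus less than $1$. Hence $q\ne0$.

Since $f$ has a pole at $1$ and $\mathcal X$ is bounded, $1$ is isolated in $\mathcal Y$. So $\mathcal Y$ is a finite group. The map $f$ sends the unit circle to a line, so $\mathcal X\setminus\{1\}$ is a non-empty finite set of collinear points.

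The non-zero elements of $\mathcal X$, if there are any, form a finite group. A line meets the unit circle at most twice, so this group has order at most $3$. Moreover $0,j,j^2$ are not collinear. Thus $\mathcal X\setminus\{1\}$ is one of
$$\{0\},\qquad\{-1\},\qquad\{0,-1\},\qquad\{j,j^2\}.$$

In the first two cases, $\mathcal Y=\{1,-1\}$ and $(x,y)$ is real. In the last two cases, $\mathcal Y=\{1,j,j^2\}$. The points $f(j)$ and $f(j^2)$ are at the same distance from $1$, which excludes $\{0,-1\}$. The map $f$ cannot fix both $j$ and $j^2$, since $(j-1)^2\ne(j^2-1)^2$. So $f$ exchanges them, and $(x,y)$ is special. Each case contradicts our hypothesis.

Hence $0\in\mathcal Y$. If $q\ne0$, it follows that $1-q=f(0)\in\mathcal X$. Whether or not $q=0$, we get
$$|q-1|\le1.\tag{3}$$

*Third, we exclude $q=2$.*

In this case $f(z)=(z+1)/(z-1)$, and both $x$ and $y$ are non-real. Since $-1=f(0)\in\mathcal X$, we have $-x\in\mathcal X$, and so $f(-x)=1/y\in\mathcal Y$. Hence $|y|=1$, and $x=f(y)$ is purely imaginary and non-zero.

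Now $x^4$ is a positive element of $\mathcal X$. Every positive $z\neq1$ has $|f(z)|>1$, so $x^4=1$. Thus $(x,y)=(\pm i,\mp i)$ is special, a contradiction.

*Finally, we use the cone twice.*

Put $q'=q-2\neq0$. By (3) and $q\ne2$, we have $|1-q'|=|3-q|>1$.

There is a path, with labels in $\{0,y\}\subseteq\mathcal Y$, for which
$$\xi=\prod_e\Bigl(1+\frac{q'}{Y_e-1}\Bigr)$$
is non-real and satisfies $|\xi|>1$. Indeed, each edge labelled $0$ contributes the factor $1-q'$. If $q$ is non-real, one such edge suffices. If $q$ is real, take many such edges and one edge labelled $y$, whose factor is non-real.

By (D), the direction of $q'\xi^{-k}$ has a limit point with positive real part. So we may fix $k$ such that
$$\eta=1+\frac{q'}{\xi^k-1}\quad\text{satisfies}\quad|\eta|>1.$$

Concatenate $k$ copies of the path, and let $H$ be the parallel composition of $m$ copies of the result. By Lemma 4.2, we have $Z^{\ne}_{q'}(H)\ne0$ and $R_{q'}(H)=\eta^m$. Let $H_2$ be the cone over the cone over $H$. Its labels lie in $\mathcal Y$, and
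$$Z_q^{\ne}(H_2)=(q-2)(q-3)Z_{q'}^{\ne}(H)\ne0,\qquad R_q(H_2)=\frac{q-1}{q-3}\,\eta^m.$$
This last number belongs to $\mathcal Y$ by item 5 of Lemma 4.2. As $q\ne1$, its modulus exceeds $1$ for large $m$. This contradicts the first step. ∎

## 5. Zeros of the Tutte polynomial along a curve, and reliability roots

The next lemma is a form of Sokal's argument for theta graphs [19].

**Lemma 5.1.** *Let $q$ and $\xi$ be holomorphic functions on an open disc $U$. Assume that $q$ omits the values $0$ and $1$, that $|\xi|>1$, and that $\xi$ is not constant. Then there are integers $k,m\geq 2$ such that*
$$F=\Bigl(1+\frac{q}{\xi^k-1}\Bigr)^m-(1-q)$$
*has an isolated zero in $U$.*

*Proof.* Choose $z_0\in U$ with $\gamma=\xi'(z_0)/\xi(z_0)\ne0$, and put $q_0=q(z_0)$. Let $m=\lfloor|\xi(z_0)|^k\rfloor$. Let $k\to\infty$ along a subsequence on which $m/\xi(z_0)^k$ tends to some $\omega$, necessarily of modulus $1$. Locally uniformly in $\zeta\in\mathbb C$,
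$$F(z_0+\zeta/k)\longrightarrow\exp\bigl(\omega q_0e^{-\gamma\zeta}\bigr)-(1-q_0).$$
The limit is not constant. It vanishes when $\omega q_0e^{-\gamma\zeta}$ equals a non-zero logarithm of $1-q_0$, and this happens for some $\zeta$. Hurwitz's theorem gives the result. ∎

**Theorem 5.2.** *Let $z\mapsto(x(z),y(z))$ be a non-constant holomorphic map from an open disc $U$ to $\mathbb C^2$. Assume that its image lies neither in the hyperbola $q=1$ nor in the line $y=1$. Then there is a graph $G$ such that $t(G;x(z),y(z))$ has an isolated zero in $U$.*

Since $U$ may be shrunk, the isolated zeros are dense on the curve.

*Proof.* *First, assume that $x$ is not identically $1$.* A non-constant holomorphic function is open. So we may choose $z_0$ whose image is ordinary and has $q\ne0$. We may also require that each non-constant coordinate be non-zero at $z_0$.

Suppose that $x$ is not constant. By Theorem 4.3, there is a network $H$ such that, at $z_0$, we have $b_H\ne0$ and the function $\xi=X(w_H)$ has modulus greater than $1$. If $\xi$ is constant, replace $H$ by the series composition of many copies of $H$ and one edge. This replaces $\xi$ by $\xi^Nx$, which is not constant and has modulus greater than $1$ at $z_0$.

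Shrink $U$ around $z_0$ so that $b_H$ does not vanish and Lemma 5.1 applies. Let $G$ be the parallel composition of $m$ copies of the series composition of $k$ copies of $H$. By Lemma 3.2,
$$a_G=\Bigl(\frac{b_H^k(\xi^k-1)}{x-1}\Bigr)^m\ne0,\qquad t(G)=\frac{a_G\,F}{y-1}.$$
Thus $t(G)$ has an isolated zero. If $x$ is constant, then $y$ is not, and the symmetric construction applies, with $\overline G$ in place of $G$.

*Second, assume that $x$ is identically $1$.* We must show that the zeros of the polynomials $t(G;1,y)$ are dense in $\mathbb C$.

The exterior of the unit disc is covered by an example of Brown and Colbourn [4]. For a cycle of length $m$ in which each edge is replaced by $k$ parallel edges, Lemma 3.2 gives
$$t(G;1,y)=(1+y+\dots+y^{k-1})^{m-1}(y^k+m-1).$$
The $k$-th roots of the numbers $1-m$ are dense in $|y|\ge1$.

Now let $D$ be an open disc contained in $|y|<1$. Apply Lemma 5.1 on $D$, with $q=-1$ and $\xi=(2-y)/(1-y)$. Let $\Theta$ be the parallel composition of $m$ paths of length $k$, with all labels equal to $y$. By items 1 and 3 of Lemma 4.2,
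$$Z_{-1}(\Theta)=-Z^{\ne}_{-1}(\Theta)\,F,$$
and $Z_{-1}^{\ne}(\Theta)$ does not vanish on $D$. So $Z_{-1}(\Theta)$ has an isolated zero in $D$. By item 4, it equals the value of $q^{-1}Z_q(\widehat\Theta)$ at $q=0$.

Let $G_N$ be obtained from $\widehat\Theta$ by replacing each edge at the apex with $N$ parallel paths of length two. At $q=0$, with all its labels equal to $y$, this replacement network has
$$Z_0^{\ne}=(2y-2)^N\ne0,\qquad R_0=\Bigl(\frac{1+y}{2}\Bigr)^N.$$
The latter tends to $0$ locally uniformly on $D$. By (1) and item 2 of Lemma 4.2, the polynomial $t(G_N;1,y)$, divided by a function that does not vanish on $D$, converges locally uniformly to $Z_{-1}(\Theta)$. By Hurwitz's theorem, it has a zero in $D$ for large $N$. ∎

The graphs $G_N$ are simple, which gives the last assertion of the following corollary.

**Corollary 5.3.** *Flow roots of bridgeless graphs are dense in $\mathbb C$. Reliability roots are dense in $\mathbb C$, and those of simple graphs are dense outside the unit disc.* ∎

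**Example 5.4.** In the last construction take $z_0=0$, so that $\gamma=1/2$ and $m=2^k$. The limit equation in Lemma 5.1 is $\exp(-e^{-\zeta/2})=2$, which has the solution $\zeta_0=-2\ln\ln2+2i\pi$.

Join the apex to each vertex of $\Theta$ by sufficiently many parallel edges. They have the label $y^N$, which also tends to $0$. We obtain a graph on $n=2^k(k-1)+3$ vertices with a reliability root $(1+o(1))\,k/\zeta_0$. Its modulus is asymptotic to $(\log_2n)/|\zeta_0|$, where $|\zeta_0|\approx6.33$.

## 6. Efficient construction of weights, and proof of the dichotomy

We identify a weight $b/a$ with the line through $(a,b)$. We use the chordal distance
$$d\bigl(b/a,\ b'/a'\bigr)=\frac{|ab'-a'b|}{\|(a,b)\|\,\|(a',b')\|},$$
for which $\mathbb P$ has diameter $1$. If $g$ is a Möbius map and $\|Dg\|$ is its spherical derivative, then
$$d(gP,gQ)^2=\|Dg(P)\|\,\|Dg(Q)\|\;d(P,Q)^2.\tag{4}$$

**Lemma 6.1.** *Fix an ordinary algebraic point $(x,y)$. Given $P\in\mathbb Q(i)\cup\{\infty\}$ and an integer $n\geq 1$, one can construct a network $H$ with $d(w_H,P)\le2^{-n}$ and compute $(a_H,b_H)$ exactly, in time polynomial in $n$ and the size of $P$.*

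*Proof.* By Lemma 3.2, composition with a given network, in series or in parallel, acts linearly on the pair $(a,b)$. Call *context* a finite sequence of such operations whose matrix is invertible. A context acts on weights as a Möbius map. Let $\Gamma$ be the closure of the set of these maps in $PGL_2(\mathbb C)$. It is stable under composition.

*First, we find contracting maps in $\Gamma$.* By Theorem 4.3, $\Gamma$ contains the group of all maps $w\mapsto w\oplus u$ with $Y(u)\ne0$. This group is transitive on the complement of its fixed set, which is $\{\infty,1/(1-y)\}$. Symmetrically, $\Gamma$ contains a group that is transitive on the complement of $\{0,1-x\}$.

These two fixed sets are disjoint because $q\ne1$. So the two groups generate a subgroup of $\Gamma$ that is transitive on $\mathbb P$. As $(x,y)\ne(1,1)$, at least one of them is conjugate to the group of all maps $z\mapsto\mu z$ with $\mu\ne0$. By conjugation, every point $P$ is fixed by an element of $\Gamma$ whose derivative at $P$ is $1/4$.

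*Second, we reduce to finitely many contexts.* Approximate this element closely by a context $g$, and use (4). We obtain an open neighbourhood $U_P$ of $P$ and a number $\delta_P>0$ such that, for each $P'\in U_P$, the map $g$ is $\frac12$-Lipschitz on the ball of radius $\delta_P$ around $g^{-1}P'$.

Finitely many of the sets $U_P$ cover $\mathbb P$. Fix such a cover with its contexts, and let $\delta\le1$ be a positive lower bound for the corresponding $\delta_P$. By Theorem 4.3, we may also fix finitely many networks whose weights come within $\delta/2$ of every point of $\mathbb P$. All these data depend only on $(x,y)$.

*Third, we give the algorithm.* Put $P_0=P$. For $0\le r<n$, choose a member of the cover containing $P_r$. Let $g_r$ be its context, and put $P_{r+1}=g_r^{-1}P_r$. Then choose one of the fixed networks whose weight is within $\delta$ of $P_n$, and apply to it $g_{n-1},\dots,g_0$ in this order.

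At each step the distance to the corresponding point $P_r$ is at least halved. So the final weight is within $2^{-n}$ of $P$, and the final network has $O(n)$ edges.

All homogeneous coordinates are obtained by $O(n)$ multiplications by fixed invertible matrices over $\mathbb Q(x,y,i)$, so they have polynomial size. Each choice requires only a fixed precision, since the cover has a positive Lebesgue number. ∎

**Proof of Theorem 3.6.** The tractable cases are (C2).

Let $(x,y)$ be ordinary, and suppose that we have an oracle approximating $|t(G)|$ within a factor $K$ for graphs. Such an oracle also decides whether $t(G)=0$. By (C1), it suffices to compute $t(G)$ exactly in polynomial time. Loops and bridges contribute the factors $y$ and $x$. So let $e$ be an edge that is neither, and put
$$\alpha=t(G\backslash e),\qquad \alpha'=t(G/e),\qquad\text{so that}\quad t(G)=\alpha+\alpha'.$$

If $\alpha'=0$, we continue with $G\backslash e$. Otherwise, put $P^*=-\alpha/\alpha'$, so that $t(G)=(1-P^*)\,t(G/e)$. We will compute $P^*$ exactly and continue with $G/e$. In both cases there is a single recursive call, on a graph with fewer edges.

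Let $\lambda=\|(\alpha,\alpha')\|>0$. By Lemma 3.2, every network $H$ that has a weight satisfies
$$|t(G[H])|=|\alpha a_H+\alpha' b_H|=\lambda\,\|(a_H,b_H)\|\;d(w_H,P^*).$$
For the networks of Lemma 6.1, the norm of $(a_H,b_H)$ can be computed within a factor $2$. One oracle call therefore gives a number $\Delta(H)$ within a factor $2K$ of $\lambda\,d(w_H,P^*)$.

Assume that we know a ball of radius $\rho$ containing $P^*$. Initially $\rho=1$. Put $\varepsilon=1/(16K^2)$. Choose points with rational coordinates that come within $\varepsilon\rho/2$ of every point of the ball. Their number is bounded in terms of $K$, and each needs $O(1+\log(1/\rho))$ bits.

For each of these points, construct by Lemma 6.1 a network whose weight is within $\varepsilon\rho/2$ of it. One of these weights is within $\varepsilon\rho$ of $P^*$. So the network that minimizes $\Delta$ has a weight within $4K^2\varepsilon\rho=\rho/4$ of $P^*$. The corresponding chosen point is the centre of a ball of radius $\rho/2$ containing $P^*$. Iterating, we locate $P^*$ within chordal distance $2^{-n}$, in time polynomial in $n$ and $|E|$.

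The Tutte polynomials of $G\backslash e$ and $G/e$ have degree at most $|E|$, and non-negative integer coefficients with sum at most $2^{|E|}$. Hence $P^*$ is an element of $\mathbb Q(x,y)$ of logarithmic height $O(|E|)$. In particular, its minimal polynomial has coefficients of $O(|E|)$ bits, and $|P^*|\le2^{O(|E|)}$. The chordal approximation thus provides as many binary digits of $P^*$ as (C3) requires, and we recover $P^*$ exactly. This proves hardness for graphs at ordinary points.

It remains to treat $y=1$, where $x$ is non-real. The point $(1,x)$ is ordinary, and the cographic matroid of $G$ satisfies $t(M^*(G);x,1)=t(G;1,x)$. So the problem is #P-hard for cographic matroids. Since graphic and cographic matroids are regular, the proof is complete. ∎

**Remark 6.2.** The constant $K$ can be replaced by $2^{|E|^{1-\varepsilon}}$ for any fixed $\varepsilon>0$. Indeed, gluing $N$ copies of $G$ at a vertex raises $t(G)$ to the power $N$, and one takes $N=|E|^{\lceil1/\varepsilon\rceil}$.

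**Remark 6.3.** Up to inequality (3), the proof of Theorem 4.3 uses only series and parallel compositions. So series–parallel networks already have dense weights at ordinary points with $|q-1|>1$. At these points the reduction preserves planarity, and by Vertigan's theorem on exact evaluation [21], the hardness holds for planar graphs. The cone does not preserve planarity, and we do not classify the planar problem for $|q-1|\le1$.
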